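\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}

\def\ZZ{{\mathbb Z}}
\def\QQ{{\mathbb Q}}
\def\RR{{\mathbb R}}
\def\CC{{\mathbb C}}
\def\FF{{\mathbb F}}
\def\cO{{\mathcal O}}
\def\cL{{\mathcal L}}
\def\cQ{{\mathcal Q}}
\def\fC{{\mathfrak C}}
\def\fP{{\mathfrak P}}
\def\ev{{\rm ev}}
\def\pt{{\rm pt}}
\def\vir{^{\rm vir}}
\def\lp#1{\langle #1\rangle}

\title{Rational connectedness and simple connectedness\\
of symplectic Fano hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

A \emph{symplectic hypersurface of degree $d$} in $P=\CC P^N$, $N\geq2$, is a closed submanifold $X$ of real codimension two which is symplectic for the Fubini--Study form $\omega$ and is Poincar\'e dual to $dH$. Here $H$ is the hyperplane class. If $h$ is the restriction of $H$, then
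$$c_1(X)=rh,\qquad r=N+1-d .$$
We call $X$ \emph{Fano} when $d\leq N$.

An algebraic Fano hypersurface is rationally connected and simply connected, as is every Fano manifold \cite{Ca1,Ca2,KMM}. The symplectic counterpart of the first property is the following. A closed symplectic manifold is \emph{symplectically rationally connected} if it has a nonzero genus zero Gromov--Witten invariant with two point insertions. This leads to two questions.

\medskip
{\bf Question I}: Is every symplectic Fano hypersurface symplectically rationally connected?

{\bf Question II}: Is every symplectic Fano hypersurface simply connected?
\medskip

The algebraic arguments do not apply. We are given neither an isotopy from $X$ to a complex hypersurface nor a Stein structure on its complement. So we cannot appeal to the Lefschetz hyperplane theorem, and Kodaira vanishing is not available either.

Hind identified the symplectic hypersurfaces of degrees one and two in $\CC P^3$ \cite{Hi}. Pieloch showed that a symplectically rationally connected manifold has finite fundamental group \cite{Pi}. The closest work is that of T.-J.~Li and Pusey-Nazzaro \cite{LP}. By counting conics, they answered Question I for $2d\leq N+2$. They showed that in this range the order of $\pi_1(X)$ divides $d!\,(d-1)!$, and that symplectic quadrics are simply connected. They also predicted a positive answer to Question I in all Fano degrees \cite[\S1.2]{LP}.

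In this paper we answer both questions.

\begin{theo}\label{thm:rc}
Every symplectic hypersurface $X\subset\CC P^N$ of degree $d\leq N$ is symplectically rationally connected. More precisely, some invariant $\langle\pt,\pt,h^k\rangle$ is nonzero, and no quantum power of the point class vanishes.
\end{theo}

\begin{theo}\label{thm:sc}
Every symplectic hypersurface $X\subset\CC P^N$ of degree $d\leq N$ is simply connected.
\end{theo}

Neither statement extends to $d=N+1$, as a plane cubic already shows.

Here is the plan of the proof. We choose an almost complex structure $J$ on $P$ for which $X$ is the zero set of a $J$-holomorphic section of $\cO(d)$. A two-pointed stable map of degree $e$ to $P$ has a \emph{spine}, the chain of components joining the two marked points. The maps whose spine lies in $X$ are the zeros of a section of a bundle $V$ of rank $de+1$. The Euler class of $V$ can be evaluated in two ways. Localized at the zeros, it gives a correspondence from $X$ to itself. After $J$ is deformed to the standard complex structure, it becomes an explicit class on a toric orbifold.

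In cohomology this class is a product of nef divisors. It follows that quantum multiplication by $h$ is given, up to a scalar, by an irreducible matrix with nonnegative entries. Theorem \ref{thm:rc} then comes from the Perron--Frobenius theorem.

The correspondences lift to the universal cover of $X$, because a spine is simply connected. Hence the order of $\pi_1(X)$ divides the integer counts of spines through two points. The difficulty is that these counts contain factorials. Consider the lines through a point. They lie in $X$ when equations of degrees $1,2,\ldots,d$ hold, so their class vanishes modulo every prime $\ell\leq d$. In K-theory the factor $m$ is replaced by $1-q^m$. Modulo $\ell$ this is not zero; it only vanishes to higher order at $q=1$. For curves of degree $e$ the relevant expression is
$$\prod_{m=1}^{de}(1-q^m)\Big/\prod_{m=1}^{e}(1-q^m)^{N+1}.$$
When $d\leq N$ and $e$ is large, it keeps a pole at $q=1$ after reduction modulo $\ell$. We use this growth to show that the associated $q$-difference operator does not factor modulo $\ell$. A connected cover of $X$ of degree divisible by $\ell$ would produce a factorization.

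Several of the tools are borrowed. The Euler class description of curves in a hypersurface is due to Kontsevich \cite{Ko}, and bundles of this kind are used in the almost complex setting in \cite{LZ}. The contraction of tails and the use of graph spaces go back to Givental \cite{Gi}; we use them in the form of \cite{CKM,CK}. The toric orbifold is Jinzenji's \cite{Ji}, and the $q$-hypergeometric series appears in \cite{GT}. The Perron--Frobenius theorem has been applied to quantum cohomology before, for example in \cite{CL}. The lifting of curves to the universal cover is the mechanism of \cite{Pi,LP}. The K-theoretic virtual class is that of Abouzaid, McLean and Smith \cite{AMS1,AMS2}.

Section 2 constructs the correspondences and computes them. Section 3 proves Theorem \ref{thm:rc}. Section 4 is purely algebraic and treats the difference operator. Theorem \ref{thm:sc} is proved in Section 5.

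\section{Construction of the correspondences}

In this section we attach to $X$ a family of pairings, in cohomology and in K-theory, and express them by integrals that depend only on $N$ and $d$.

We fix a symplectic hypersurface $\iota\colon X\to P$ of degree $d\leq N$, and put $n=N-1$. It is connected, since two components would have positive degrees and would therefore meet. We write $K$ for topological $K^0$, $\iota_!$ for the Gysin maps, and $\chi(X,\eta)=\int_X{\rm ch}(\eta)\,{\rm Td}(X)$.

\begin{lemm}\label{lem:J}
Let $J_X$ be a compatible almost complex structure on $X$. There are a tame almost complex structure $J$ on $P$ extending $J_X$, a complex connection $\nabla$ on $\cO(1)$, and a smooth section $s$ of $\cO(d)$ such that $\nabla^{0,1}s=0$ and $s$ vanishes transversally, exactly along $X$.
\end{lemm}

\begin{proof}
Identify a neighborhood of $X$ with a disc bundle in the symplectic normal bundle, and choose a Hermitian connection on the latter. Let $J$ be $J_X$ on horizontal vectors and multiplication by $\sqrt{-1}$ on vertical ones. It is tame near $X$. After shrinking the neighborhood we extend it to a tame structure on $P$.

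Let $s$ be the tautological section of the pullback of the normal bundle. Then $\nabla s$ is the vertical projection, which is complex linear. Using $s$, glue this bundle to the trivial bundle on $P-X$. The result has first Chern class $dH$, so it is isomorphic to $\cO(d)$. On the punctured neighborhood the connection form $\nabla s/s$ has type $(1,0)$. Multiplying it by a cutoff function extends the connection to $P$ and keeps $\nabla^{0,1}s=0$. Finally, every connection on $\cO(d)$ is induced by one on $\cO(1)$.
\end{proof}

We fix such data, with $J_X$ generic in the sense of \cite[\S6.2]{MS}.

We next recall the toric orbifolds of \cite{Ji}. For $e\geq1$, let $\fC_e$ be the stack of chains $C$ of rational curves with marked points $x_1,x_2$ at the two ends and an ample line bundle $\cL$ of degree $e$. For $u\in\CC^{e-1}$ consider the curve in $\CC P^e$ given by
$$y_ay_b=u_{a+1}\cdots u_{b-1}\,y_{a+1}y_{b-1},\qquad 0\leq a,\quad a+2\leq b\leq e,$$
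marked at the first and last coordinate points. For $0<j<e$, its chart $y_j=1$ is the plane curve $y_{j-1}y_{j+1}=u_j$. Thus it is a chain with one node for each $u_j=0$, and $u_j$ is the smoothing parameter of that node. The induced morphism $[\CC^{e-1}/(\CC^*)^{e+1}]\to\fC_e$ is bijective on isomorphism classes and on automorphism groups, and it is \'etale. Hence it is an isomorphism.

Let $H_j$ be the line bundle on $\fC_e$ spanned by $y_j\in H^0(C,\cL)$. We write tensor products additively, and use the same letter for a line bundle and its first Chern class. Then $H_0=\cL|_{x_1}$, $H_e=\cL|_{x_2}$, and $u_j$ is a section of $2H_j-H_{j-1}-H_{j+1}$.

Let $V$ be the bundle with fiber $H^0(C,\cL^d)$. The $de+1$ distinct monomials $y_j^{d-m}y_{j+1}^m$ are nonzero on every fiber and have distinct weights under $y_j\mapsto c^jy_j$. So they form a basis, and
\begin{equation}\label{eq:V}
V=\bigoplus_{0\leq j<e}\ \bigoplus_{0\leq m<d}\bigl((d-m)H_j+mH_{j+1}\bigr)\ \oplus\ dH_e .
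\end{equation}
We let $V^\circ$ be the sum of the summands other than the first and the last. The projections to those two summands, $dH_0$ and $dH_e$, are the evaluations at $x_1$ and $x_2$.

Let $\cQ_e$ be the stack over $\fC_e$ of vectors $a_j\in H_j^{\oplus(N+1)}$, $0\leq j\leq e$, such that
$$a_0\neq0,\qquad a_e\neq0,\qquad (a_j,u_j)\neq0\quad(0<j<e).$$
These conditions say that $\sum a_j$, an $(N+1)$-tuple of sections of $\cL$, has no base point at a marked point or a node. So $\cQ_e$ is the smooth proper orbifold of two-pointed stable quasimaps to $P$ \cite{CKM}. The evaluation maps $\ev_1,\ev_2\colon\cQ_e\to P$ are given by $a_0$ and $a_e$.

\begin{lemm}\label{lem:nef}
Each $H_j$ is nef on $\cQ_e$.
\end{lemm}

\begin{proof}
Given a point, we find a section of a positive multiple of $H_j$ that does not vanish there. If $a_j\neq0$, we take a coordinate of $a_j$. Otherwise let $k<j<l$ be the nearest indices with $a_k,a_l\neq0$. Then $u_m\neq0$ for $k<m<l$, and
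$$(l-k)H_j=(l-j)H_k+(j-k)H_l+\sum_{k<m<l}g_m(2H_m-H_{m-1}-H_{m+1}),$$
where $g_m=(\min(j,m)-k)(l-\max(j,m))>0$. A monomial in these $u_m$ and in coordinates of $a_k,a_l$ is the required section.
\end{proof}

Now let $M(J)$ be the space of two-pointed genus zero stable $J$-holomorphic maps $f\colon C\to P$ of degree $e$. Each node of $C$ that does not join two components of the spine cuts off an unmarked subcurve, which we call a tail.

Let $\fP$ be the smooth stack of two-pointed genus zero prestable curves with a line bundle $L$ of degree $e$, nonnegative on every component. The tails $T$ sweep out Cartier divisors on its universal curve. Put
$$\cL=L\Bigl(\sum\nolimits_T\deg(L|_T)\,T\Bigr).$$
This bundle has degree zero on each component off the spine, and nonnegative degree on the others. Contracting the components of degree zero gives a morphism $\fP\to\fC_e$. The inclusion $L\to\cL$ gives a map of vector bundles
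\begin{equation}\label{eq:res}
H^0(C,L^d)\longrightarrow V .
\end{equation}
On each fiber, its kernel consists of the sections that vanish on the spine.

A line bundle on a genus zero curve is determined, up to a unique isomorphism, by its multidegree and its fiber at $x_1$. Using the multidegree of $f$ and the line $\cO(1)_{f(x_1)}$, we obtain a continuous map $M(J)\to\fP$. We pull back $H_j$, $V$ and $V^\circ$ along it. This construction also works when $J$ varies in a path. For the standard structure $J_0$, these bundles are pulled back by the birational morphism
$$c\colon M(J_0)\longrightarrow\cQ_e$$
that replaces tails by base points. This morphism commutes with $\ev_1$ and $\ev_2$.

\begin{lemm}\label{lem:section}
Let $J$ be as in Lemma \ref{lem:J}. On $M(J)$ we have $V=V^\circ\oplus\ev_1^*\cO(d)\oplus\ev_2^*\cO(d)$, and $V$ has a continuous section
$$\Phi=(\Phi^\circ,\ev_1^*s,\ev_2^*s)$$
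whose zero locus $Z$ consists of the maps with spine in $X$. For $f$ with smooth domain, $\Phi(f)=f^*s\in H^0(C,f^*\cO(d))$.
\end{lemm}

\begin{proof}
The connection makes $f^*\cO(1)$ a holomorphic line bundle, canonically isomorphic to $L$, and $f^*s$ is a holomorphic section of its $d$-th power. We let $\Phi(f)$ be the image of $f^*s$ under \eqref{eq:res}. Only continuity needs proof. Sections of $L^d$ are determined by their values at finitely many smooth points. So it is enough to show that the isomorphism $L\cong f^*\cO(1)$ varies continuously away from the nodes.

Let $f_k\to f$ in $M(J)$. Choose a divisor $D$ of distinct nonspecial points on $C$ with the multidegree of $f$, and divisors $D_k\to D$ on the domains $C_k$. Let $\phi_k$ be a holomorphic section of $f_k^*\cO(1)$ with divisor $D_k$ and $\sup|\phi_k|=1$. By elliptic estimates, a subsequence converges away from the nodes to a bounded holomorphic section $\phi$ that vanishes on $D$.

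On a neck $[-R,R]\times S^1$ of small energy we have $|df_k|\leq\epsilon\exp(-\mu(R-|\tau|))$, where $\tau$ is the first coordinate, $\mu>0$ is fixed, and $\epsilon$ tends to zero with the energy \cite[Lemma 4.7.3]{MS}. Trivialize $\cO(1)$ near the image of the neck, with connection form $\theta$. The Cauchy kernel of the cylinder is bounded away from its pole. It therefore gives a solution of $\bar\partial g=-(f_k^*\theta)^{0,1}$ with $\sup|g|=O(\epsilon)$, uniformly in $R$.

The function $\exp(-g)\phi_k$ is holomorphic on the neck. By the maximum principle, $\phi\neq0$. Its averages over the two boundary circles agree, so letting $\epsilon\to0$ shows that the two values of $\phi$ at each node agree. Hence $\phi$ is a nonzero section on $C$ of the trivial bundle $f^*\cO(1)(-D)$, and $\phi(x_1)\neq0$. Thus the sections $\phi_k$, once normalized at $x_1$, converge to the normalized section with divisor $D$. This is the continuity we need.
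\end{proof}

To integrate over $M(J)$ we use the global Kuranishi charts of \cite[\S6]{AMS1}; see also \cite{AMS2,BX,HS}. For every tame $J$ they provide a stably complex orbifold $U$, presented as the quotient of a manifold by a compact Lie group. It carries a complex orbibundle $E$ with a continuous section whose zero locus is $M(J)$, automorphism groups included. Classes and bundles on $M(J)$ extend to a neighborhood in $U$. We may multiply by the Thom class of the section and integrate, or multiply by its Koszul complex and take the orbifold index \cite{Ka}. This defines
$$\textstyle\int\vir\colon\check H^*(M(J);\QQ)\to\QQ\qquad\text{and}\qquad\chi\vir\colon K(M(J))\to\ZZ,$$
where $K$ is formed from orbibundles. We use three properties of this construction.
\begin{enumerate}
\item[(a)] On the open set of regular maps with smooth domain and no automorphisms, the virtual class is the usual fundamental class.
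\item[(b)] For a class defined on the moduli space of a path of tame structures, the values of $\int\vir$, or of $\chi\vir$, at the two ends agree.
\item[(c)] For $J_0$, these maps are the ordinary integral and the holomorphic Euler characteristic on the complex orbifold $M(J_0)$.
\end{enumerate}
Concerning (c), the stable complex structure is obtained by deforming the linearized Cauchy--Riemann operators to their complex linear parts. For $J_0$ these operators are complex linear and surjective. So $TU-E$ restricts to the complex tangent bundle of $M(J_0)$, and Kawasaki's formula for $\chi\vir$ is the Riemann--Roch formula for $M(J_0)$.

Let $J$ again be as in Lemma \ref{lem:J}, and extend $\Phi$ near $M(J)$, keeping its last two components of the same form. The resulting section of $E\oplus V$ has the compact zero locus $Z$. Let $\vartheta$ be its Thom class and $\kappa$ its Koszul class. On a small neighborhood $U'$ of $Z$, both evaluation maps land in a tubular neighborhood of $X$, so classes on $X$ pull back to $U'$. For $\alpha,\beta\in H^*(X;\QQ)$, for $\eta,\eta'\in K(X)$, and for any integral combination $\xi$ of the line bundles $H_j$, we define
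$$\Gamma_e(\alpha,\beta)=\int_{U'}\vartheta\,\ev_1^*\alpha\,\ev_2^*\beta,\qquad
B_{e,\xi}(\eta,\eta')={\rm ind}_{U'}\bigl(\kappa\otimes\xi\otimes\ev_1^*\eta\otimes\ev_2^*\eta'\bigr).$$

\begin{prop}\label{prop:compare}
We have
\begin{align}
\Gamma_e(\alpha,\beta)&=\int_{\cQ_e}c_{\rm top}(V^\circ)\,\ev_1^*\iota_!\alpha\,\ev_2^*\iota_!\beta,\label{eq:Gamma}\\
B_{e,\xi}(\eta,\eta')&=\chi\bigl(\cQ_e,\ \lambda_{-1}(V^{\circ\vee})\otimes\xi\otimes\ev_1^*\iota_!\eta\otimes\ev_2^*\iota_!\eta'\bigr).\label{eq:B}
\end{align}
\end{prop}

\begin{proof}
Scale $\Phi^\circ$ to zero. During this homotopy the zeros stay in the compact set of maps in $M(J)$ with both marked points on $X$, so the two pairings do not change. In either theory, the Gysin map $\iota_!$ is multiplication by the Thom class of $s$. Hence the pairings equal the right hand sides, with $\int\vir$ and $\chi\vir$ on $M(J)$ in place of $\int$ and $\chi$ on $\cQ_e$.

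The classes that now appear are defined along a path from $J$ to $J_0$. By (b) and (c) we may compute on $M(J_0)$. Finally, $c$ is a proper birational morphism of smooth orbifolds. So it preserves the fundamental class, and $Rc_*\cO=\cO$.
\end{proof}

\section{The proof of rational connectedness}

We now identify $\Gamma_e$ with the Gromov--Witten invariants of $X$ and deduce Theorem \ref{thm:rc}. Since $X$ is monotone, its invariants are defined by the pseudocycles of \cite[\S6.6]{MS}. We write $\langle\alpha,\beta\rangle_e$ for the sum of the two-point invariants over all classes of $h$-degree $e$, and $(\alpha,\beta)=\int_X\alpha\beta$.

\begin{prop}\label{prop:gw}
If $re\geq2$, then $\Gamma_e(\alpha,\beta)=\langle\alpha,\beta\rangle_e$. If $r=e=1$, then $\Gamma_1(\alpha,\beta)=\langle\alpha,\beta\rangle_1+d!\,(\alpha,\beta)$.
\end{prop}

\begin{proof}
The Thom class $\vartheta$ defines a class on $Z$, in the homology dual to \v Cech cohomology, of real dimension $2(re+n-1)$. The pairing $\Gamma_e$ is its image under $\ev=(\ev_1,\ev_2)\colon Z\to X\times X$.

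Let $Z^*\subset Z$ be the open set of simple maps with smooth domain. These are the maps to $X$ that define $\langle\ ,\ \rangle_e$. Let $f\in Z^*$, and let $D^X$ and $D^P$ be the linearized operators of $f$ in $X$ and in $P$. Differentiating the identity $\bar\partial(f^*s)=\nabla s(\bar\partial_Jf)$ shows that the exact sequence
$$0\to f^*TX\to f^*TP\xrightarrow{\nabla s}f^*\cO(d)\to0$$
intertwines $D^X$, $D^P$ and $\bar\partial$. The outer operators are surjective. Hence so is $D^P$, and
$$0\to\ker D^X\to\ker D^P\to H^0(f^*\cO(d))\to0$$
is exact. The last map is the derivative of $\Phi$, so $\Phi$ is transversal along $Z^*$. The sequence respects orientations, because the deformation of $D^P$ to its complex linear part preserves $f^*TX$ and is constant on the quotient. By (a), our class restricts to the fundamental class of $Z^*$.

For a map in $Z-Z^*$, the spine is a map to $X$ that has degree less than $e$, or is reducible, or is multiply covered. If it is constant, the map is sent by $\ev$ to the diagonal. Otherwise we pass to the underlying simple stable map \cite[Proposition 6.1.2 and Theorem 6.2.6]{MS}. This shows that $\ev(Z-Z^*)$ is covered by the diagonal and by smooth images of manifolds of dimension at most $2(re+n-2)$.

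If $re\geq2$, the diagonal obeys the same dimension bound. A generic cycle of complementary dimension in $X\times X$ then misses the compact set $\ev(Z-Z^*)$. Both pairings count its intersections with $Z^*$, so they agree.

If $r=e=1$, the two-pointed lines in $X$ form a closed manifold in $Z$ containing $Z^*$, and $\ev(Z-Z^*)$ lies in the diagonal. So the two pairings differ by a multiple of $(\ ,\ )$. We have $\langle1,\pt\rangle_1=0$. Since $\cQ_1=P\times P$, formula \eqref{eq:Gamma} gives $\Gamma_1(1,\pt)=d\cdot(d-1)!$. Hence the multiple is $d!$.
\end{proof}

For example, let $N=2d-2$. The fiber of $\cQ_2\to P\times P$ is the weighted projective space $\mathbb P(1^{N+1},2)$, so
\begin{equation}\label{eq:half}
\int_{\cQ_2}H_0^NH_1^{N+1}H_2^N=\tfrac12 .
\end{equation}
We get $\langle\pt,\pt\rangle_2=d!\,(d-1)!/2$, in agreement with \cite[Theorem 1.10]{LP}.

\begin{proof}[Proof of Theorem \ref{thm:rc}]
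Consider the quantum product $*$ on $H^*(X;\RR)$ with the Novikov variable set to $1$. Put $x=h$ if $r\geq2$, and $x=h+d!$ if $r=1$. By the divisor axiom and Proposition \ref{prop:gw},
$$(x*\alpha,\beta)=(h\alpha,\beta)+\sum_{e\geq1}e\,\Gamma_e(\alpha,\beta).$$
Let $A$ be the span of $1,h,\ldots,h^n$. Its orthogonal complement is $\ker\iota_!$, so \eqref{eq:Gamma} gives $x*A\subset A$. Since $x^{*a}$ is $h^a$ plus terms of lower degree, $A$ is the subalgebra generated by $x$.

The coefficient of $h^{n-b}$ in $x*h^a$ is $(x*h^a,h^b)/d$. By \eqref{eq:V} and \eqref{eq:Gamma}, $\Gamma_e(h^a,h^b)$ is the integral of a polynomial in the $H_j$ with nonnegative coefficients. By Lemma \ref{lem:nef}, every monomial has a nonnegative integral. So the matrix of $x*$ on $A$ is nonnegative.

We claim that it is irreducible. The cup product leads from $h^a$ to $h^{a+1}$, so we need to lead every $h^a$ back to $1$.

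Suppose first that $r\geq2$. On $\cQ_1$, all coefficients of
$$c_{\rm top}(V^\circ)=\prod_{m=1}^{d-1}\bigl((d-m)H_0+mH_1\bigr)$$
are positive. Hence $h^{a+1-r}$ occurs in $x*h^a$ for $r-1\leq a\leq n$. We descend until the exponent is at most $r-1$, climb to $r-1$, and descend to $0$.

Suppose next that $r=1$, so that $d-1=n$. Let $1\leq a\leq n$ and $b=n+1-a$. On $\cQ_2$, the class $c_{\rm top}(V^\circ)$ contains the monomial $H_0^{n-a}H_1^{N+1}H_2^{n-b}$. By \eqref{eq:half}, $\Gamma_2(h^a,h^b)>0$, and so $h^{a-1}$ occurs in $x*h^a$. This proves the claim.

By the Perron--Frobenius theorem, there are $\lambda>0$ and a linear form $\psi$ on $A$ with $\psi(x*\alpha)=\lambda\psi(\alpha)$ and $\psi(h^a)>0$ for all $a\leq n$. Normalize it by $\psi(1)=1$. As $x$ generates $A$, the form $\psi$ is a ring homomorphism. Since $\pt=h^n/d$, we have $\psi(\pt^{*k})>0$ for all $k$. In particular $\pt*\pt$ is a nonzero element of $A$, so it pairs nontrivially with some $h^k$. This pairing is a sum of invariants $\langle\pt,\pt,h^k\rangle$.
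\end{proof}

\section{A difference operator modulo a prime}

This section concerns only the orbifolds $\cQ_e$. We study the ideals of $K(P)$ that are stable, modulo a prime, under the correspondences in \eqref{eq:B}.

Write $K(P)=\ZZ[t]/(1-t)^{N+1}$ with $t=[\cO(-1)]$, and let $t_j$ be the K-class of the line bundle $-H_j$. For $e\geq1$ and a Laurent monomial $\xi$ in the $t_j$, define endomorphisms of $K(P)$ by
$$\Theta_{e,\xi}(\alpha)=\ev_{2*}\bigl(\lambda_{-1}(V^{\circ\vee})\,\xi\,\ev_1^*\alpha\bigr),\qquad
T_{e,\xi}(\alpha)=\Theta_{e,\xi}\bigl((1-t^d)\alpha\bigr).$$

Fix a prime $\ell$. For an integer $m\neq0$, let $\lp m$ be the largest power of $\ell$ dividing $m$. In $\FF_\ell[t]$ we have
$$1-t^d=(1-t)^{\lp d}\,\gamma(t),\qquad\gamma(1)\neq0 .$$
We set $\nu=N+1-\lp d$, which is at least $1$.

\begin{prop}\label{prop:ideal}
Consider the operators $T_{e,\xi}$ on $K(P)/\ell$.
\begin{enumerate}
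\item[(1)] If $0<w<\nu$, the ideal generated by $(1-t)^w$ is not stable under all of them.
\item[(2)] Their images are not all contained in the ideal generated by $1-t$.
\end{enumerate}
\end{prop}

The proof needs two lemmas. We introduce variables $q$ and $Q$, and put
$$T_e=\sum_{k\geq0}q^{-k}\,T_{e,(t_0/t_1)^k},\qquad T=1+\sum_{e\geq1}Q^eT_e .$$
By Riemann--Roch for orbifolds, the coefficient of $q^{-k}$ is a quasi-polynomial in $k$ with values in integer matrices. So $T_e$ is the expansion of a matrix over $\ZZ[q^{\pm1}]$ divided by a power of some $1-q^m$. In particular it can be reduced modulo $\ell$ to a matrix over $\FF_\ell(q)$. The same holds for the coefficients of
$$I=\sum_{e\geq0}Q^eI_e(t),\qquad I_e(t)=\frac{\prod_{m=1}^{de}(1-t^dq^m)}{\prod_{m=1}^e(1-tq^m)^{N+1}} .$$
Let $\sigma$ be the operator that multiplies the coefficient of $Q^e$ by $tq^e$. It satisfies $\sigma Q=qQ\sigma$.

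\begin{lemm}\label{lem:regular}
For every $F\in\ZZ[\sigma]$, we have $T\bigl(F(\sigma)I\bigr)\in K(P)[q^{\pm1}][[Q]]$.
\end{lemm}

\begin{proof}
This is the graph space argument of \cite{Gi,CK}. Add to the coordinates of $\cQ_e$ a section $u_0$ of $H_0-H_1$, and replace the condition $a_0\neq0$ by $(a_0,u_0)\neq0$. The result $\cQ_e^+$ is a smooth proper toric orbifold. It is the space of quasimaps with one parametrized component and one marked point lying over $\infty$ \cite{CKM}. The vector $a_e$ maps it to $P$.

Let $\CC^*$ scale $u_0$, so that the conormal class of $\{u_0=0\}$ is $q^{-1}t_0/t_1$. Consider the class
$$F(t_0)\prod_{0\leq j<e}\ \prod_{0\leq m<d}\bigl(1-t_j^{d-m}t_{j+1}^m\bigr).$$
Its equivariant pushforward to $P$ lies in $K(P)[q^{\pm1}]$. We compute it by localization.

The fixed components are indexed by $0\leq k\leq e$. On the $k$-th one, $a_j=0$ and $u_j\neq0$ for $j<k$, and $u_k=0$ if $k<e$. It is a copy of $\cQ_{e-k}$, or of $P$ if $k=e$. On it we have $t_j=q^{k-j}t_k$ for $j\leq k$. The factors with $j<k$, divided by the contributions of the normal directions $a_0,\ldots,a_{k-1}$, give $I_k(t_k)$. If $k<e$, the other factors give $(1-t_k^d)\lambda_{-1}(V^{\circ\vee})$ for $\cQ_{e-k}$, and the normal direction $u_k$ gives $(1-q^{-1}t_k/t_{k+1})^{-1}$. So the pushforward is
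$$F(q^et)I_e(t)+\sum_{k<e}T_{e-k}\bigl(F(q^kt)I_k(t)\bigr).$$
This is the coefficient of $Q^e$ in $T(F(\sigma)I)$.
\end{proof}

From here on we work modulo $\ell$ and expand at $q=1$. Put $q=1+z$ and $R=\FF_\ell[[z]]$, and let $v$ be the $z$-adic valuation on $\FF_\ell((z))$. Then $v(1-q^m)=\lp m$. In the twisted polynomial ring $R[[Q]][\sigma]$ consider
$$D=(1-\sigma)^\nu-Q\rho(\sigma),\qquad\rho(\sigma)=\gamma(q\sigma)\prod_{m=1}^{d-1}(1-q^m\sigma^d).$$
From the definition of $I_e$ we get $(1-tq^e)^\nu I_e=\rho(tq^{e-1})I_{e-1}$. Therefore
\begin{equation}\label{eq:DI}
DI=(1-t)^\nu .
\end{equation}

For $1\leq S\leq\infty$, let $\varphi_S(j)=\sum_{m=1}^j\min(S,\lp m)$. Counting the multiples of each power of $\ell$ gives
$$\varphi_S(j)=j+\sum_{k\geq1}\bigl(\min(S,\ell^k)-\min(S,\ell^{k-1})\bigr)\lfloor j/\ell^k\rfloor .$$
A term with $\ell^k\leq\min(S,j)$ equals $(1-1/\ell)j+O(\ell^k)$. At most one other term is nonzero, and it is at most $j$. Hence, uniformly in $S$ and $j\geq1$,
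\begin{equation}\label{eq:phi}
\varphi_S(j)=(1-1/\ell)\,j\log_\ell\min(S,j)+O(j).
\end{equation}

\begin{lemm}\label{lem:irred}
There is no factorization $D=D_1D_2$ in $R[[Q]][\sigma]$ with $D_i\equiv(1-\sigma)^{w_i}$ modulo $Q$ and $w_1,w_2\geq1$.
\end{lemm}

\begin{proof}
Suppose that there is one. Then $w_1+w_2=\nu$. Write $D_1=\sum_jQ^jF_j(\sigma)$ and $D_2=\sum_jQ^jF'_j(\sigma)$ with $F_j,F_j'\in R[\sigma]$.

Let $S$ be a large integer that is not a power of $\ell$. For any $\tau\in R$ with $v(1-\tau)=S$ and any $m\neq0$, we have
\begin{equation}\label{eq:val}
v(1-\tau q^m)=\min(S,\lp m),\qquad v(1-\tau^dq^m)=\min(\lp dS,\lp m).
\end{equation}
Take $\tau=1+z^S$, and let the ring act on $\FF_\ell((z))[[Q]]$ by $\sigma(Q^m)=\tau q^mQ^m$. Put $y_m=1-\tau q^m$ and $\rho_m=\rho(\tau q^m)$. These are nonzero by \eqref{eq:val}. The operators $D$, $D_1$, $D_2$ are triangular with nonzero diagonal, hence invertible. The coefficient of $Q^k$ in $D^{-1}(Q^m)$ is
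$$G(k,m)=\frac{\rho_m\cdots\rho_{k-1}}{(y_m\cdots y_k)^\nu}\qquad(k\geq m).$$

Choose a power $e$ of $\ell$ with $e>S$, so that $v(y_0)=v(y_e)=S$. Apply the identity $D_2D^{-1}D_1=1$ to the series $1$, take the coefficient of $Q^e$, and divide by $G(e,0)$. We obtain
\begin{equation}\label{eq:sum}
\sum_{j+k\leq e}\bigl(F_j(\tau)\,p_j\bigr)\bigl(F_k'(\tau q^{e-k})\,p_k'\bigr)=0,
\end{equation}
where
$$p_j=\prod_{m=0}^{j-1}\frac{y_m^\nu}{\rho_m},\qquad p_k'=\prod_{m=e-k+1}^{e}\frac{y_m^\nu}{\rho_{m-1}} .$$

Up to a unit, $\rho_0\cdots\rho_{j-1}$ is the product of the $1-\tau^dq^m$ over the integers $0<m<dj$ that are not divisible by $d$. By \eqref{eq:val}, its valuation is $\varphi_{\lp dS}(dj-1)-\lp d\,\varphi_S(j-1)$. Hence, for $j\geq1$,
$$v(p_j)=\nu S+\delta(j),\qquad\delta(j)=(N+1)\varphi_S(j-1)-\varphi_{\lp dS}(dj-1).$$
The same computation, with $\tau q^e$ in place of $\tau$ and $-m$ in place of $m$, gives $v(p_j')=\nu S+\delta(j)$. By \eqref{eq:phi},
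$$\delta(j)=r\,(1-1/\ell)\,j\log_\ell\min(S,j)+O(j),$$
uniformly in $S$. Here we use the Fano condition $r>0$. It shows that $\delta(j)\geq0$ once $\min(S,j)$ exceeds a constant. So there is $C$ such that $\delta(j)\geq-C$ for all $j\geq1$ and all large $S$.

Take $S>C$. The first bracket in \eqref{eq:sum} has valuation $w_1S$ for $j=0$. For $j\geq1$ its valuation is at least $\nu S-C>w_1S$. In the same way, the second bracket has valuation $w_2S$ for $k=0$, and larger valuation for $k\geq1$. Thus the term $j=k=0$ has strictly smaller valuation than all the others, and the sum cannot vanish.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:ideal}]
(1) Suppose that the ideal is stable. Then $T$ induces an invertible operator modulo $(\ell,(1-t)^w)$, and we work in this quotient. By Lemma \ref{lem:regular}, each vector $T((1-\sigma)^aI)$ lies in the free $R[[Q]]$-module with basis $1,1-t,\ldots,(1-t)^{w-1}$. It is congruent to $(1-t)^a$ modulo $Q$. So the vectors with $a<w$ form a basis, and the vector with $a=w$ is a combination of them with coefficients in $QR[[Q]]$.

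Since $T$ is $R[[Q]]$-linear and invertible, we obtain an operator
$$D_2=(1-\sigma)^w+\sum_{a<w}b_a(1-\sigma)^a,\qquad b_a\in QR[[Q]],$$
with $D_2I=0$. Moreover, no nonzero operator of degree less than $w$ in $\sigma$ kills $I$. By \eqref{eq:DI}, $DI=0$ in the quotient. Division with remainder now gives $D=D_1D_2$, and $D_1\equiv(1-\sigma)^{\nu-w}$ modulo $Q$. This contradicts Lemma \ref{lem:irred}.

(2) Otherwise $T$ induces the identity modulo $(\ell,1-t)$. By Lemma \ref{lem:regular}, $I_e(1)\in R$ for every $e$. But
$$v(I_e(1))=\varphi_\infty(de)-(N+1)\varphi_\infty(e),$$
which is negative for large $e$ by \eqref{eq:phi}.
\end{proof}

\section{The proof of simple connectedness}

We now prove Theorem \ref{thm:sc}. A closed symplectically rationally connected manifold has finite fundamental group (\cite{Pi}; see also \cite[Theorems 1.3 and 1.9]{LP}). So $\pi_1(X)$ is finite by Theorem \ref{thm:rc}. Suppose that a prime $\ell$ divides its order, and let $\pi\colon\tilde X\to X$ be the universal cover.

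We call a class $\eta\in K(X)$ \emph{divisible} if $\pi^*\eta$ is a multiple of $\ell$ modulo torsion. The divisible classes form an ideal that contains $\ell$. It does not contain $1$, as we see by taking ranks. It does contain the class $[\pt]$ of a point, because $\tilde X$ is connected and so $\pi^*[\pt]=|\pi_1(X)|\,[\pt]$.

\begin{lemm}\label{lem:lift}
If $\eta$ is divisible, then so is $\iota^*\Theta_{e,\xi}(\iota_!\eta)$, for all $e$ and $\xi$.
\end{lemm}

\begin{proof}
For $f\in Z$, the spine is simply connected and is mapped into $X$. It therefore determines a homotopy class of paths in $X$ from $f(x_1)$ to $f(x_2)$. This class is invariant under the automorphisms of $f$. It varies continuously on $Z$, since for nearby maps it is represented by uniformly close paths. Thus the covers $\ev_1^*\tilde X$ and $\ev_2^*\tilde X$ are isomorphic over $Z$. After shrinking $U'$, they are isomorphic over $U'$.

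Call this finite cover $\tilde U'$. It has two maps $\tilde\ev_1,\tilde\ev_2$ to $\tilde X$. We define a $\ZZ$-valued bilinear form on $K(\tilde X)$ by
$$\tilde B(\zeta,\zeta')={\rm ind}_{\tilde U'}\bigl(\kappa\otimes\xi\otimes\tilde\ev_1^*\zeta\otimes\tilde\ev_2^*\zeta'\bigr).$$
Pushing forward to $U'$ gives $\tilde B(\pi^*\eta,\zeta')=B_{e,\xi}(\eta,\pi_!\zeta')$. Put $\eta_1=\iota^*\Theta_{e,\xi}(\iota_!\eta)$. By \eqref{eq:B} and the projection formula,
$$\tilde B(\pi^*\eta,\zeta')=\chi\bigl(P,\Theta_{e,\xi}(\iota_!\eta)\cdot\iota_!\pi_!\zeta'\bigr)=\chi(\tilde X,\pi^*\eta_1\cdot\zeta').$$
If $\eta$ is divisible, the left hand side is a multiple of $\ell$ for every $\zeta'$. By Poincar\'e duality in K-theory, the pairing $\chi(\tilde X,\zeta\zeta')$ is unimodular on $K(\tilde X)$ modulo torsion. Hence $\eta_1$ is divisible.
\end{proof}

Let $W\subset K(P)/\ell$ be the ideal of those $\alpha$ for which $\iota^*\alpha$ is divisible. It is a proper ideal of $\FF_\ell[t]/(1-t)^{N+1}$, so it is generated by $(1-t)^w$ for some $w\geq1$. We have
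$$\iota_!\iota^*\alpha=(1-t^d)\alpha\qquad\text{and}\qquad\iota_![\pt]=(1-t)^N .$$
So Lemma \ref{lem:lift} shows that $W$ is stable under every $T_{e,\xi}$, and that it contains every $\Theta_{e,\xi}((1-t)^N)$. By Proposition \ref{prop:ideal}(1), $w\geq\nu$.

Now let $W'\subset K(P)/\ell$ be the ideal generated by $(1-t)^{\nu-1}$. Multiplication by $1-t^d$ maps $W'$ into the line spanned by $(1-t)^N$. Therefore
$$T_{e,\xi}(W')\subset W\subset W'$$
for all $e$ and $\xi$. If $\nu\geq2$, this contradicts Proposition \ref{prop:ideal}(1). If $\nu=1$, then $W'$ is the whole ring, and this contradicts Proposition \ref{prop:ideal}(2).

Hence no prime divides the order of $\pi_1(X)$, and $X$ is simply connected.\qed

\end{document}
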